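\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Rotation invariance of critical self-avoiding polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the critical measure on self-avoiding polygons of the honeycomb lattice is asymptotically invariant under all rotations, with an error bounded by a power of the mesh. This is part of the symmetry required by the conjecture that its scaling limit is the conformal restriction measure on SLE$_{8/3}$ loops. The proof uses an exact balance of forces and torques among the local deformations of a polygon, together with the renewal structure of bridges.
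\end{abstract}

\section{Introduction}

The self-avoiding walk was one of the reasons for introducing conformal restriction. Lawler, Schramm and Werner \cite{LSW} showed that SLE$_{8/3}$ is the only random simple chord with this property. They concluded in \cite{LSWsaw} that it is the only candidate for a conformally invariant scaling limit of the walk, and Werner \cite{W} constructed the corresponding measure on loops. The restriction property is exact on the lattice. The difficulty is to show that the limit has symmetries which the lattice lacks.

Most is known for the honeycomb lattice. Duminil-Copin and Smirnov \cite{DS} identified the critical weight $x=(2+\sqrt2)^{-1/2}$. Glazman and Manolescu \cite{GM} extended this to the integrable weights of Nienhuis \cite{N,IC}, and showed that the boundary two-point function of a half-plane does not depend on the angles of its rows. A recent series of preprints \cite{Ostrip,Oren,Omass,Omark,Ounif} determines several critical exponents, including the size exponent $3/4$. These results give no continuous symmetry. For critical random-cluster models, rotation invariance was proved in \cite{DKKMO}, and conformal invariance in \cite{OFK}. The proof in \cite{DKKMO} rests on positive association and on a star--triangle coupling, neither of which is available for self-avoiding walks.

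Let $\mu_\delta$ be the measure that gives mass $x^{|\gamma|}$ to each self-avoiding polygon $\gamma$ of the honeycomb lattice of mesh $\delta$, where $|\gamma|$ is the number of vertices. We regard $\gamma$ as a point of the space $\K$ of non-empty compact subsets of $\C$, with the Hausdorff metric. For $s>0$, let $\K_s$ consist of the sets that have diameter at least $s$ and lie in $\{|z|\le1/s\}$.

\begin{theorem}\label{main}
There is an $a>0$ with the following property. If $F$ is a Lipschitz function on $\K$ that vanishes outside some $\K_s$, then
\[
\bigl|\mu_\delta[F(e^{i\theta}\gamma)]-\mu_\delta[F(\gamma)]\bigr|\le C_F\,\delta^a
\qquad(\theta\in\mathbb R,\ 0<\delta\le1).
\]
If $F$ also vanishes on the sets that come within distance $s$ of a finite set $Z$, the same holds for $\chi F$, where $\chi(\gamma)$ is any function of the set of points of $Z$ surrounded by $\gamma$.
\end{theorem}

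For small $s$, the mass $\mu_\delta[\K_s]$ lies between a positive constant and $\delta^{-o(1)}$ (see \S\ref{s.pre}), so the error is small in comparison. Two consequences are immediate.
\begin{enumerate}
\item Let $\varphi\ge0$ be a rotation-invariant Lipschitz function, equal to $1$ on $\K_{2s}$ and to $0$ outside $\K_s$, with $s$ small. The probability measures $\varphi\mu_\delta/\mu_\delta[\varphi]$ have subsequential limits, and all these limits are rotation invariant.
\item Let $m_\delta(A)$ be the mass of the polygons that go around a bounded annular domain $A$. If $A'$ is an annular domain that goes around $A$, and $\overline{A'}\subset A$, then $m_\delta(e^{i\theta}A')\le m_\delta(A)+C\delta^a$ for all $\theta$.
\end{enumerate}
We do not prove that the limit is unique, or that it is invariant under dilations. Convergence to SLE$_{8/3}$ remains open. The proof uses five estimates from the preprints cited above, which are stated in \S\ref{s.pre}.

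Here is the idea. To each infinitesimal rigid motion $v$ we attach a signed combination $D_v$ of local moves which preserves the critical measure exactly. We must show that at large scales $D_v$ acts as a non-zero multiple of the motion $v$. When $v$ is a horizontal translation, a cancellation shows that $D_v$ leaves the large vertical oscillations of the polygon unchanged. These oscillations reveal where the polygon contains long strings of irreducible bridges, and there are such strings near each of its points. By the law of large numbers, all the strings move at the same speed. They carry the rest of the polygon with them. The balance of torques then gives the theorem.

Section~\ref{s.pre} fixes notation, and Section~\ref{s.eq} constructs $D_v$. Sections~\ref{s.turn} and~\ref{s.cuts} locate the strings of bridges. Section~\ref{s.cont} controls the self-contacts that could spoil the cancellation. Horizontal translations are treated in Section~\ref{s.hor} and rotations in Section~\ref{s.rot}. We end with two remarks.

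\section{Preliminaries}\label{s.pre}

\noindent{\bf The lattice.}
We work at mesh $1$ and write $\mu=\mu_1$, $R=1/\delta$. Tile $\C$ by equilateral triangles of side $1$, with corners in $\mathbb Z+e^{i\pi/3}\mathbb Z$. Their centers are the vertices of the honeycomb lattice. A hexagonal face is identified with its center. The \emph{height} of $z$ is $h(z)=2\im z/\sqrt3$. The \emph{line} $y\in\mathbb Z$ is $\{h=y\}$, and a \emph{band} lies between two consecutive lines. Each vertex has one vertical edge, whose midpoint lies on a line and is called a \emph{port}. The vertex is \emph{high} or \emph{low} according as this edge goes up or down. Walks are self-avoiding and may start or end at ports. A walk with $n$ vertices has weight $x^n$, and the weight of a family is the sum of the weights of its members.

\medbreak\noindent{\bf Bridges.}
A \emph{bridge} joins ports on two lines and stays between these lines. A walk joining a low vertex of minimal height to a high vertex of maximal height is viewed as a bridge by adding two half-edges. A \emph{cut} of a bridge is a line that it meets exactly once. The cuts divide it into irreducible bridges, which we call its \emph{pieces}. Conversely, any sequence of pieces forms a bridge. This decomposition is due to Kesten \cite{K}.

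\medbreak\noindent{\bf Typical polygons.}
We consider walks and polygons in a disk of radius $O(R)$ about the origin. A family of them is \emph{negligible} if its weight is $O(R^{-A})$ for every $A$. A property holds \emph{typically} if it fails only on a negligible family. When it contains a factor $R^{o(1)}$, we mean that this is so with $R^\epsilon$ in its place, for each $\epsilon>0$.

\medbreak\noindent{\bf Known estimates.}
\begin{itemize}
\item[(E1)] The weights of the irreducible bridges going up from a fixed port form a probability measure $\PP$. Their height $H$ satisfies $\PP[H>t]\le Ct^{-3/4}$ and, for large $t$, $\PP[t/C<H\le t]\ge ct^{-3/4}$ \cite[\S2.2, \S2.3, \S3.1]{Oren}. The bridges of height $t$ from a fixed port have weight at most $Ct^{-1/4}$ \cite[Theorem 1.1]{Ostrip}.
\item[(E2)] The weight of all the walks in a disk of radius $R$ is $R^{O(1)}$ \cite[\S3]{Omass}.
\item[(E3)] Typically, every subwalk $\sigma$ satisfies $|\sigma|\le R^{o(1)}(1+\diam\sigma)^{4/3}$ and $\diam\sigma\le R^{o(1)}|\sigma|^{3/4}$ \cite[\S1.2]{Omass}.
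\item[(E4)] The sum of $|\gamma|^2x^{|\gamma|}$ over the translation classes of polygons of diameter at most $t$ is at most $t^{2/3+o(1)}$ \cite[Theorem 1.1]{Omark}.
\item[(E5)] Let $Z(t)$ be the sum of $\prod 2x^{|\gamma|}$ over the families of disjoint polygons that surround the center of a regular lattice hexagon of inradius $t$ and lie inside it. Then $Z(t)\asymp t^{1/12}$ \cite[Theorem 1.3]{Ounif}.
\end{itemize}

By (E2), the polygons that contain a walk from a negligible family are negligible. By (E3), (E4) and a dyadic sum, the polygons through a given edge have finite weight, and
\begin{equation}\label{tail}
\text{the translation classes with $\diam\gamma\ge t$ have weight at most }t^{-2+o(1)}.
\end{equation}
Hence $\mu[R\K_s]\le R^{o(1)}$. Also $Z(bt)\le Z(t)e^{2m}$, where $m$ is the weight of the polygons allowed in $Z(bt)$ but not in $Z(t)$. Taking $b$ large in (E5), we get $\mu[R\K_s]\ge c$ for small $s$.

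\medbreak\noindent{\bf Regularity of bridges.}
Typically, every bridge contained in $\gamma$, with $\ell$ pieces of which the highest has height $m$, satisfies
\begin{equation}\label{reg}
\ell\le R^{o(1)}m^{3/4},\qquad\text{total height}\le R^{o(1)}m.
\end{equation}
The first bound follows from $\PP[H>m]\ge cm^{-3/4}$. The second follows from the first, from $\E[e^{H/m};H\le m]\le1+Cm^{-3/4}$, and from Markov's inequality.

\section{Forces and torques}\label{s.eq}

An \emph{arc} of $\gamma$ on a face $f$ is a component of $\gamma\cap\partial f$. Its length is its number of edges, which is at least one. We define two kinds of \emph{moves} $m$ based at $f$. Each has a rate $r_m>0$ and a direction $u_m$, which is a unit vector.

\medbreak\noindent{\bf Flips.}
If $\gamma$ has just one arc on $f$, of length $k\le5$, replace it by the complementary arc. The direction points from the middle of the old arc to the center of $f$. The rates for $k=1,\dots,5$ are
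\begin{equation}\label{rates}
2-\sqrt2,\quad\sqrt3,\quad3+\sqrt2,\quad2\sqrt3+\sqrt6,\quad4+2\sqrt2.
\end{equation}

\noindent{\bf Shunts.}
Suppose that $\gamma$ has exactly two arcs on $f_1=f$: a single edge $e_1$, and an arc of length $k\le3$. Let $f_2$ be the face across $e_1$. Then $e_1$ is an interior edge of an arc on $f_2$. If $f_2$ has another arc, the first has length $3$ and the second is the edge $e_2$ opposite to $e_1$. In that case go on across $e_2$. This produces a straight row $f_1,\dots,f_l$ whose last face has one arc. Now flip $f_l,f_{l-1},\dots,f_1$ in turn. Each flip leaves just one arc on the next face, so this is possible. The resulting move has \emph{length} $l$, direction $f_2-f_1$, and rate $\sqrt2\,x^{4-2k}$.

\medbreak
Call a vector field \emph{rigid} if $v(z)=b+i\omega z$ with $b\in\C$ and $\omega\in\mathbb R$. For a move based at $f$, let $v_m$ be the scalar product of $u_m$ and $v(f)$.

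\begin{proposition}\label{ward}
Let $v$ be rigid. Each move $m$ from $\gamma$ to $\gamma'$ has a reverse $m'$, with $x^{|\gamma|}r_m=x^{|\gamma'|}r_{m'}$ and $v_{m'}=-v_m$. For every polygon $\gamma$, the sum of $r_mv_m$ over its moves is zero.
\end{proposition}

This is a form, at loop weight zero, of the conservation law for the discrete stress-energy tensor of Chelkak, Glazman and Smirnov \cite{CGS}. The numbers $\tau_e$ below are logarithmic derivatives of the integrable weights. We verify the statement directly.

\begin{proof}
A flip changes $|\gamma|$ by $6-2k$, and \eqref{rates} gives the first claim for flips. A shunt is reversed by the shunt along $f_l,\dots,f_1$. If $k'$ is the parameter of the latter, then $|\gamma'|-|\gamma|=2k'-2k$, as required. The component of a rigid field along a straight row is constant, so $v_{m'}=-v_m$.

Give each edge $e$ a tension $\tau_e$. If $e\in\gamma$, let $\tau_e=2$ when $\gamma$ turns the same way at both ends of $e$, and $\tau_e=1$ otherwise. If $e\notin\gamma$, let $\tau_e$ be $0$, $-\sqrt2$ or $t:=-1-2\sqrt2$ according as $\gamma$ visits no, one or both ends of $e$. Put $T_f=\sum_{e\subset\partial f}\tau_en_{f,e}$, where $n_{f,e}$ is the outward unit normal. An edge between $f$ and $f'$ contributes $\tau_e(f'-f)\cdot(v(f)-v(f'))=0$ to $\sum_fT_f\cdot v(f)$. It remains to check that $-T_f$ is the sum of $r_mu_m$ over the moves based at $f$.

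For a face with one arc, adding the tensions gives \eqref{rates}. For two opposite arcs of equal length, three arcs, or $\gamma=\partial f$, both sides vanish by symmetry. Up to symmetry three cases remain. We list the tensions around $f$, with normals $n_0,\dots,n_5$:
\[
\begin{array}{c|c|c}
\text{arc lengths}&\text{tensions}&-T_f\\ \hline
1,1&(2,\ t,\ 2,\ -\sqrt2,\ 0,\ -\sqrt2)&(\sqrt2-1)(n_0+n_2)\\
1,2&(2,\ t,\ 1,\ 1,\ -\sqrt2,\ -\sqrt2)&\sqrt2\,n_0\\
1,3&(2,\ t,\ 1,\ 2,\ 1,\ t)&(2+2\sqrt2)\,n_0
\end{array}
\]
The coefficients are the rates of the shunts.
\end{proof}

Write $\Delta_mG$ for the change of a function $G$ under the move $m$. For a rigid field $v$ and a sixth root of unity $e$, set
\[
D_vG(\gamma)=\sum_mr_mv_m\Delta_mG,\qquad
\nabla_eG(\gamma)=\frac{G(\gamma+e)-G(\gamma-e)}2.
\]
Proposition~\ref{ward} and translation invariance show that, if $F$ has finite support,
\begin{equation}\label{skew}
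\mu[F\,D_vG]=-\mu[G\,D_vF],\qquad\mu[F\,\nabla_eG]=-\mu[G\,\nabla_eF].
\end{equation}
In particular, $\mu[D_vF]=0$. A move changes the weight by a bounded factor, and so does each stage of a shunt. Hence the neighbors of a negligible family are negligible.

\section{The cost of a turn}\label{s.turn}

Let $\alpha$ and $\alpha'$ be independent sequences of $\PP$-distributed pieces, going down from the same port. Let $q_j$ be the probability that their first $j$ pieces have only the first vertex in common, and that $\alpha$ has no other vertex at that height. Put $q_0=1$.

\begin{proposition}\label{turn}
$q_j\le j^{-1+o(1)}$.
\end{proposition}

Estimates for adjacent strings of bridges also appear in \cite{Omass,Oren}, and a subpolynomial bound for the number of folding points of a square-lattice bridge is proved in \cite{Sq}. We give a proof of the form that we need.

Fix large $D_1\le D_2\le D_3$. Call a walk from a fixed port an \emph{arch} if it has the following two properties, where depth is measured from its highest band.
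\begin{itemize}
\item It visits this band once, through three vertices from left to right. The parts before and after are bridges with heights in $[10D_2,D_3]$.
\item Between any two vertices of depth at most $D_1$, it stays at depth at most $D_2$.
\end{itemize}

\begin{lemma}\label{arch}
For each integer $r\ge1$, the weight of the arches is at most $C_rD_3^{7/4+1/r}/D_1$ when $D_1$ is large.
\end{lemma}

\begin{proof}
Let $D=3^{-r-3}D_1$. It suffices to bound by $C_rD_3^{3/4+1/r}$ the weight of the arches whose highest band is within $D$ of a given height $H_0$. Let $\mathcal O$ be the set of these arches with $n$ vertices. Let $\mathcal B$ be the set of bridges from the same port with $n\pm1$ vertices and height at most $3D_3$. By (E1), it is enough to show that $\rho:=|\mathcal O|/|\mathcal B|\le C_rD_3^{1/r}$ whenever $\mathcal O\neq\emptyset$.

A walk between ports is coded by its successive \emph{visits} to bands. Each visit has a direction, left or right, and at least two vertices. It crosses the band if its number of vertices is even, and turns back otherwise. For a rightward visit $s$ of $\beta$, let $\beta^s$ be the path obtained by exchanging $2k\leftrightarrow2k+1$ in this entry of the code. This applies a glide reflection to the rest of the path. These operations are commuting involutions.

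Call $(\beta,s,t)$ a \emph{triple} if $\beta\in\mathcal B$, $s\le t$ are rightward visits, $\beta^s$ and $\beta^t$ belong to $\mathcal O$, the part of $\beta$ before $s$ lies below the band of $s$, and the part after $t$ lies above the band of $t$. We claim that if these two bands are within $3^rD$ of $H_0$, then $(\beta^{st},s,t)$ is again a triple.

We may assume that $s<t$, and need only prove $\beta^{st}\in\mathcal B$. Let $\Gamma$ be the image of all of $\beta$ under the glide reflection used at $s$. It is a descending bridge. The path $\beta^{st}$ consists of an initial part $A$, a part of $\Gamma$, and a final part $B$. The part $A$ avoids $\Gamma$ from their junction onwards, since $\beta^s$ is self-avoiding. It avoids the earlier part of $\Gamma$ as well: one lies below the band of $s$ and the other above it, except for a single vertex of one of them. In the same way $B$ avoids $\Gamma$.

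At both junctions $\Gamma$ is traveling to the right, with $A$ attached from below and $B$ from above. So $A$ and $B$ are attached on opposite sides of $\Gamma$. A common vertex would lie between the bands of $t$ and $s$. By the second property of the arch $\beta^t$, it would be joined to the two junctions by portions of $A$ and $B$ that stay within $2D_2$ of the height $H_0$. This is impossible, since $\Gamma$ separates that strip. Thus $\beta^{st}$ is self-avoiding. Its middle part also stays within $2D_2$ of $H_0$, so it is a bridge, of height at most $3D_3$. This proves the claim.

For $k\le r$, we now construct a random triple, with bands within $3^kD$ of $H_0$, such that
\begin{itemize}
\item each value of $\beta^s$ or of $\beta^t$ has probability at most $C_k/|\mathcal O|$;
\item each value of $(\beta,s)$ or of $(\beta,t)$ has probability at most $C_k\rho^{-k}/|\mathcal O|$.
\end{itemize}
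For $k=0$, take a uniform arch $o$, let $s=t$ be its highest visit, and let $\beta=o^s$.

Given the law $P$ at step $k$, take two triples that are conditionally independent given $\beta$. Keep $s$ from the first and $t$ from the second. Given $\beta$, we have $s\le t$ with probability at least $1/2$. Condition on this event and on $P(\beta)\ge1/(2|\mathcal B|)$. The marginals increase by a factor at most $4$, and the new law satisfies
\[
P'(\beta,s,t)\le8|\mathcal B|\,P(\beta,s)\,P(\beta,t)\le8C_k\rho^{-k-1}P(\beta,s).
\]
Replace $\beta$ by $\beta^{st}$, which exchanges the two arches. The pair $(\beta^{st},t)$ determines $\beta^s$. Summing the last bound over $s$ with $\beta^s$ fixed gives at most $8C_k^2\rho^{-k-1}/|\mathcal O|$. The pair $(\beta^{st},s)$ is treated symmetrically. This completes the induction.

Finally, $(\beta,s)$ takes at most $CD_3|\mathcal O|$ values, because $s$ is the first visit of $\beta^s$ to its band. Hence $\rho^r\le C_rD_3$.
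\end{proof}

\begin{proof}[Proof of Proposition~\ref{turn}]
Fix a small $\epsilon>0$. We show by induction that $q_j\le A(1+j)^{\epsilon-1}$ for some $A$. Let
\[
D_1^{3/4}=j^{1-\epsilon/4},\qquad D_2^{3/4}=j^{1-\epsilon^2/8},\qquad D_3^{3/4}=j^{1+\epsilon/8}.
\]
Call a sequence \emph{good} if it has a cut at a depth in $[D_1,D_2]$, its first $j/2$ pieces have total height at least $20D_2$, and its first $j$ pieces have total height at most $D_3$.

Argue as for \eqref{reg}. Except with probability smaller than every power of $j$, a sequence that is not good has either a piece of index at most $j^{1-\epsilon/5}$ higher than $D_2/2$, or a piece of index at most $j$ higher than $D_3j^{-\epsilon/16}$. The $i$th piece is independent of the event defining $q_{i-1}$. These cases therefore contribute to $q_j$ at most
\[
C_\epsilon A\bigl(j^{\epsilon-\epsilon^2/5}j^{-1+\epsilon^2/8}+j^\epsilon j^{-1-5\epsilon/64}\bigr)=A\cdot o(j^{\epsilon-1}).
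\]

Let $q$ be the contribution of the good pairs. Stop $\alpha$ and $\alpha'$ after any two numbers of pieces in $[j/2,j]$, and join them. The resulting walk determines both, since the junction is its first highest vertex. Flip the face on the upper right of its rightmost highest vertex. After a reflection if necessary, we get an arch with parameters $D_1,2D_2,D_3$. This map has bounded multiplicity and changes weights by a bounded factor. Lemma~\ref{arch} gives $j^2q\le j^{1+5\epsilon/8+o(1)}$. This closes the induction for large $j$, and we choose $A$ to cover the other values.
\end{proof}

\noindent{\bf Cutting at turns.}
Suppose that a walk is divided into bridges $\beta_0,\dots,\beta_n$, alternately ascending and descending, each of which ends at its first extreme vertex. Split $\beta_i$ into $a_i$ initial pieces, a middle part, and $b_i$ final pieces. Retain only the avoidance between the pieces on the two sides of each turn. For given numbers $a_i,b_i$ and given families of middle parts, the weight is then at most
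\begin{equation}\label{chain}
x^{-n}\prod_{i=1}^nq_{b_{i-1}\wedge a_i}\ \prod_{i=0}^n(\text{weight of the middle parts of }\beta_i).
\end{equation}
We will sum this by means of $\sum_{a,b\le\ell}q_{a\wedge b}\le\ell^{1+o(1)}$. Decompositions of this kind go back to \cite{HW}; see also \cite{DH}.

\section{Cuts}\label{s.cuts}

Given $T\le L$, call a line \emph{clear} for an ascending bridge if no subwalk that starts above the line and ends below it loses more than $T$ in height. Call it \emph{false} if it meets the bridge, is clear, and is farther than $L$ from every cut.

\begin{lemma}\label{false}
Suppose that $L\le\Lambda$ and $T\Lambda/L^2\le R^{-\epsilon}$ for a fixed $\epsilon>0$. Typically, no bridge of height at most $\Lambda$ in $\gamma$ has more than $R^{o(1)}$ false lines at mutual distances at least $3L$.
\end{lemma}

\begin{proof}
Take $n$ such lines. For each of them, let $p$ be the first highest vertex before its last crossing, and let $p'$ be the first lowest vertex after $p$. The part from $p$ to $p'$ is a descending bridge of height $O(T)$ that crosses the line. The parts between these descending bridges are ascending bridges.

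Consider an ascending part between two descending ones. Any of its cuts that lies outside the height ranges of its two neighbors is a cut of the whole bridge. Take as its middle the stretch from its first to its last piece higher than $L/2$. These pieces exist, and the pieces outside the middle lie within the height ranges of the neighbors. By (E1), such middles have weight at most $CL^{-3/2}\Lambda^{3/4}$.

As the middle of a descending part, take its highest piece. If that piece has height of order $m$, it contributes $Cm^{-3/4}$. By \eqref{reg}, the four numbers of pieces at the two adjacent turns are at most $R^{o(1)}m^{3/4}$. Summing over them, and then over dyadic $m$, gives a factor $R^{o(1)}T^{3/4}$. By \eqref{chain}, the total weight is at most
\[
R^{O(1)}\bigl(R^{o(1)}(T\Lambda/L^2)^{3/4}\bigr)^n,
\]
which is negligible when $n$ is a positive power of $R$.
\end{proof}

\begin{lemma}\label{rich}
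Fix $\epsilon>0$, and let $1\le w\le R$. Typically, every subwalk of $\gamma$ with vertical extent at least $wR^{20\epsilon}$ contains a bridge with at least $R^\epsilon$ pieces higher than $w$.
\end{lemma}

\begin{proof}
Extract a bridge of height $\Lambda=wR^{20\epsilon}-O(1)$, and put $T=wR^{4\epsilon}$. Follow it until it has lost more than $T$ in height, and cut at the first highest vertex so far. Continue until it has gained more than $T$, cut at the first lowest vertex since the previous cut point, and so on. We obtain alternating bridges higher than $T$. All lines are clear for the ascending ones.

Suppose that there are at least $R^\epsilon$ of these bridges, each with at most $R^{2\epsilon}w^{3/4}=R^{-\epsilon}T^{3/4}$ pieces. Take their highest pieces as middles. These are higher than $TR^{-o(1)}$ by \eqref{reg}, so \eqref{chain} gives a factor $R^{-\epsilon+o(1)}$ per bridge. This case is negligible. If one of the bridges has more than $R^{2\epsilon}w^{3/4}$ pieces, the conclusion follows from the first bound in \eqref{reg}.

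If there are fewer than $R^\epsilon$ bridges, an ascending one has height at least $\Lambda R^{-\epsilon}$. By Lemma~\ref{false} with $L=wR^{16\epsilon}$, it has $R^{2\epsilon}$ cuts at mutual distances at least $L$. The second bound in \eqref{reg} gives a piece higher than $w$ between any two of them.
\end{proof}

\begin{lemma}\label{thin}
Let $1\le w\le R$. Typically, every subwalk of $\gamma$ with vertical extent at most $w$ has diameter at most $wR^{o(1)}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{rich} after a rotation by $\pi/3$. A subwalk of diameter at least $CwR^{20\epsilon}$ and vertical extent at most $w$ contains a tilted bridge with $R^\epsilon$ pieces higher than $10w$. Of such a piece and its mirror image in the tilted axis, at most one has vertical extent at most $w$. These bridges therefore have weight at most $R^{O(1)}2^{-R^\epsilon}$.
\end{proof}

\section{Contacts}\label{s.cont}

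\begin{lemma}\label{share}
Typically, for any two disjoint subwalks of $\gamma$, at most $R^{o(1)}$ faces meet both of them.
\end{lemma}

\begin{proof}
Ignore the faces near the endpoints. On each shared face one of the two walks has a single arc, since a face has at most three arcs. From $n$ shared faces we can thus choose $cn$ disjoint ones on which the same walk has a single arc. Flip any subset of them in that walk. It stays self-avoiding, and the subset is recovered from its intersections with the other walk. By (E2), the weight of the original pairs is at most $R^{O(1)}(1+x^4)^{-cn}$.
\end{proof}

If $\gamma$ has $k\ge2$ arcs on $f$, exchanging the used and unused edges of $f$ \emph{splits} it into $k$ disjoint polygons, each with one arc on $f$. This follows from planarity, and it reverses the joining operation of Madras \cite{M}.

\begin{lemma}\label{short}
Typically, every shunt has length at most $R^{o(1)}$.
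\end{lemma}

\begin{proof}
Fix the row of a long shunt, and take every second face, omitting the last face of the row. These $n$ faces are disjoint, lie on the same side of $\gamma$, and have two arcs each. Splitting at all of them gives $n+1$ polygons, which form a tree with the faces as edges. This tree has a path of length $\sqrt n$ or at least $\sqrt n$ leaves.

In the first case two disjoint subwalks share $\sqrt n$ faces, and Lemma~\ref{share} applies. In the second, split off and discard any subset of the leaves. The subset is recognized from the faces that now have one arc. The possibilities for each discarded polygon have bounded total weight. The weight of this case is therefore at most $R^{O(1)}(1+c)^{-\sqrt n}$.
\end{proof}

Let $d$ be an integer with $R^{3/4}\le d\le R$. Suppose that $f$ is centered on the line $y$ and that $\gamma$ has an arc on $f$ lying below this line. We call $f$ a \emph{summit} if $\gamma$, followed from this arc in either direction, reaches the line $y-d$ before the line $y$. We use the same word for the upside-down configuration. A summit is \emph{crowded} if $\gamma$ has another arc on $f$.

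\begin{lemma}\label{summit}
The pairs consisting of a polygon and one of its summits have weight at most $(R/d)^{O(1)}R^{o(1)}$. Those with a crowded summit have weight at most $(R/d)^{O(1)}R^{-1/2+o(1)}$.
\end{lemma}

\begin{proof}
Let $Q$ stand for any factor $(R/d)^{O(1)}R^{o(1)}$. By \eqref{tail}, polygons of diameter at least $d/2$ have weight at most $Q$, and their translation classes have weight at most $QR^{-2}$. By (E3), a polygon typically has at most $Q$ disjoint subwalks of diameter $d/10$.

Flipping a summit that is not crowded creates an isolated excursion across its line. Two such excursions are separated along the polygon by a subwalk of diameter at least $d/2$. So this flip has multiplicity at most $Q$, which settles the summits that are not crowded.

Now split $\gamma$ at a crowded summit $f$ on the line $y_0$. The two descents to the line $y_0-d$ end up in different polygons $\gamma_1,\gamma_2$. A possible third polygon contributes a bounded factor. Let $\gamma_i^*$ be $\gamma_i$ or its flip at $f$, chosen so that its arc on $f$ crosses the line $y_0$.

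Fix auxiliary lines with spacing $\lfloor d/4\rfloor$, and choose one of them, $y_*$, in $[y_0-d,y_0-d/2]$. Orient $\gamma_i^*$ so that it climbs its descent towards $f$. Start it at its last crossing of $y_*$ before $f$. For a given polygon there are typically at most $Q$ possible starting points and orientations. Let $\phi_i(y)$ be the horizontal position of the first subsequent crossing of the line $y$. Then $|\phi_2(y_0)-\phi_1(y_0)|\le1$.

We count configurations by choosing $\gamma_1^*$, the translation class of $\gamma_2^*$, its vertical position, the starting points, and $y_0$. These data leave boundedly many choices for the rest. All but the choice of $y_0$ contribute $Q\cdot QR^{-2}\cdot R=Q/R$. It remains to show that $y_0$ has at most $R^{1/2+o(1)}$ possible values. Put $b=\lfloor R^{1/2}\rfloor$.

Suppose first that one of the $\gamma_i^*$ returns to $y_*$ before reaching $y_0+b$. Then $y_0$ is within $b$ of the top of that excursion, which leaves $O(b)$ values.

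Otherwise, for $0<|y-y_0|\le b$, the paths $\gamma_1$ and $\gamma_2$ stopped on the line $y$ are disjoint crossings of a strip. Their ends are in the same order as their starting points. Thus, after relabeling, $\phi_2(y)-\phi_1(y)\ge1$ for all these $y$. Equality gives a shared face, so by Lemma~\ref{share} we may assume that it occurs at most $R^{o(1)}$ times. Hence $y_0$ minimizes $\phi_2-\phi_1$ on $[y_0-b,y_0+b]$, with at most $R^{o(1)}$ ties. This condition does not involve the horizontal position of $\gamma_2^*$. It holds for at most $R^{1+o(1)}/b$ values of $y_0$.
\end{proof}

\section{Horizontal translations}\label{s.hor}

Let $N=R^\eta$. The absolute constant $\eta>0$ is chosen so small that every factor $N^{O(1)}$ in this section is less than $R^{1/10}$. Fix $s$, and let $\Omega$ be the set of polygons in $R\K_{s/2}$.

\begin{proposition}\label{flow}
There is a number $V=V(R)$, with $|V|\le N^3$, such that the following holds. Let $F:\K\to[-1,1]$ have Lipschitz constant $1/R$ and vanish outside $R\K_s$. Suppose that on $\Omega$ the function $G$ is $O(R)$, that it changes by at most $N$ under a move or a unit lattice translation, and that $\mu[1_\Omega\sum_m|\Delta_mG|]\le N$. Then
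\[
\bigl|\mu[F\,(D_1G-V\nabla_1G)]\bigr|\le N^{-1}R^{o(1)}.
\]
\end{proposition}

By symmetry, the same $V$ serves for $D_e-V\nabla_e$ when $e$ is any sixth root of unity. We will approximate $F$ by a function on which $D_1$ can be computed, and then use \eqref{skew}.

\subsection{The itinerary}

We use the scales
\[
w\asymp RN^{-200},\quad L=RN^{-204},\quad T=RN^{-410},\quad d=\lfloor RN^{-630}\rfloor,\quad\Lambda=wN^{180}.
\]
By averaging, we can choose the integer $w$ so that
\begin{equation}\label{wchoice}
\PP\bigl[\,|H-w|\le10L\,\bigr]\le CN^{-4}w^{-3/4}.
\end{equation}
The \emph{grid} is a family of lines with spacing $d$. By Lemma~\ref{summit}, we can choose its offset so that the summits on the grid have weight at most $N^{O(1)}/R$, and the crowded ones at most $N^{O(1)}R^{-3/2}$.

The \emph{itinerary} of $\gamma$ is the cyclic sequence of the grid lines that it visits, with immediate repetitions deleted. A flip changes the itinerary exactly when it is the flip of a summit on the grid, or the reverse of one.

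\begin{lemma}\label{shunt}
If a shunt changes the itinerary, then at one of its stages a face of its row is a crowded summit on the grid.
\end{lemma}

\begin{proof}
The arc of a summit has length at most $2$. So only the last flip of a shunt can be the flip of a summit, and only the first can be the reverse of one. By reversal, assume that $f_1$ is a summit on the grid just before the last flip. One stage earlier, before $f_2$ is flipped, $f_1$ has two arcs. If it is a summit at that stage, we are done. If not, the flip at $f_2$ removed the only visit to the grid line from the same excursion to which the flip at $f_1$ restores one. Then the shunt has length $2$ and preserves the itinerary.
\end{proof}

By Lemma~\ref{short}, the pairs $(\gamma,m)$ in which $m$ changes the itinerary thus have weight at most $N^{O(1)}/R$. Those in which $m$ is a shunt have weight at most $N^{O(1)}R^{-3/2}$.

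\subsection{Markers}

For a bridge $\beta$ and an integer level $y$ in its range, define a smoothed horizontal position
\[
X_y(\beta)=N\log\sum_{z\in\beta,\ |h(z)-y|\le w/2}\exp\Bigl(\frac{\re z}N-|h(z)-y|\Bigr),
\]
where $z$ runs over vertices. Moves make sense for a walk, away from its ends. Let $s_y(\beta)$ be the sum of $r_m\re(u_m)\Delta_mX_y$ over the moves of $\beta$ that involve at most $N$ faces, truncated to $[-N^3,N^3]$. It is translation invariant and depends only on the part of $\beta$ within height $w$ of $y$.

The pieces higher than $w$ divide a sequence of pieces into \emph{blocks}, which may be empty. Call a level \emph{inner} if it lies in a block, farther than $w$ from both ends of that block. For independent $\PP$-distributed pieces, the blocks are independent and identically distributed. Let $I$ be the set of inner levels of one block. By (E1), $\PP[H>w]\asymp w^{-3/4}$ and $\E[H;H\le w]\asymp w^{1/4}$. It follows that the height of a block, divided by $w$, has a bounded exponential moment and exceeds $3$ with probability bounded below. In particular $\E|I|\asymp w$. We define
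\[
V=\E\Bigl[\sum_{y\in I}s_y\Bigr]\Big/\E|I|.
\]

We next recover the inner levels, approximately, from the itinerary. Let $\beta$ be a bridge in $\gamma$ between two grid lines, of height at most $\Lambda$, oriented upwards. Call a grid line $y$ in its range an \emph{apparent cut} if $\beta$ never goes from a grid line $y_1\ge y$ down to a grid line $y_2\le y$ with $y_1-y_2\ge T$. Let $S(\beta)$ be the set of levels $y$, at distance at least $3w$ from the ends of $\beta$, such that every gap between apparent cuts that meets $[y-w,y+w]$ has length at most $w$.

\begin{lemma}\label{lln}
Typically, each such bridge $\beta$, with $n\ge1$ blocks, satisfies
\begin{gather*}
cnw-wR^{o(1)}\le|S(\beta)|\le nwR^{o(1)},\\
\Bigl|\sum_{y\in S(\beta)}(s_y(\beta)-V)\Bigr|\le wN^3R^{o(1)}\bigl(\sqrt n+nN^{-4}\bigr).
\end{gather*}
\end{lemma}

\begin{proof}
With the inner levels in place of $S(\beta)$, both bounds follow from Bernstein's inequality for the independent blocks. We also use (E2), and the fact that each block has height at most $wR^{o(1)}$ by \eqref{reg}. It is therefore enough to show that the two sets differ by at most $wR^{o(1)}(1+nN^{-4})$ levels.

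Consider a block together with the two long pieces that bound it. Call it \emph{exceptional} if this sequence has a piece with $|H-w|\le10L$, or two pieces of height at least $T$ that are at most $2d$ apart. By \eqref{wchoice} and (E1), the probability of this is at most
\[
CN^{-4}+C(w/T)^{3/4}(d/T)^{3/4}\le CN^{-4}.
\]
These events are independent for non-adjacent blocks. So there are typically at most $R^{o(1)}(1+nN^{-4})$ exceptional blocks. We count the first and last blocks among them.

An apparent cut is clear with parameter $2T$, and $2T\Lambda/L^2\le N^{-1}$. By Lemma~\ref{false}, the apparent cuts farther than $L$ from every cut are covered by $R^{o(1)}$ intervals of length $7L$. In the other direction, a grid line is an apparent cut unless it meets a piece of height at least $T$. So each cut of a block that is not exceptional is within $2d$ of an apparent cut.

Discard the levels within $3w$ of these intervals or of an exceptional block. Near any remaining level, the cuts and the apparent cuts are within $L$ of each other, and no gap between cuts has length within $10L$ of $w$. The gaps longer than $w$ then correspond, up to shifts of their ends by $L$. The two sets thus differ in at most $CnL$ further levels.
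\end{proof}

Call $\beta$ a \emph{marker} if $|S(\beta)|\ge wN^8$. The markers, as intervals of the itinerary, and the sets $S(\beta)$ are determined by the itinerary. Let $X_\beta$ be the average of $X_y(\beta)$ over $y\in S(\beta)$. Let $z_\beta$ be the point with real part $X_\beta$ on the bottom line of $\beta$.

\begin{lemma}\label{marker}
Typically, $\gamma\in\Omega$ has at most $N^{O(1)}$ markers, and the set $\{z_\beta\}$ is within Hausdorff distance $RN^{-19}$ of $\gamma$. For each marker, summing over the moves of $\gamma$ with $S(\beta)$ held fixed,
\begin{equation}\label{speed}
\sum_m|\Delta_mX_\beta|\le CN^2,\qquad
\Bigl|\sum_mr_m\re(u_m)\Delta_mX_\beta-V\Bigr|\le N^{-1}R^{o(1)}.
\end{equation}
\end{lemma}

\begin{proof}
The itinerary has length $N^{O(1)}$ by (E3). By Lemma~\ref{thin}, every vertex of $\gamma$ starts a subwalk of vertical extent $\Lambda$, and such subwalks have diameter at most $\Lambda R^{o(1)}$. By Lemma~\ref{rich}, each contains a bridge with at least $N^9$ blocks. Trimming it to a bridge between grid lines loses a bounded number of blocks, so Lemma~\ref{lln} gives a marker. The Hausdorff bound follows.

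Let $y\in S(\beta)$. There are apparent cuts on both sides of $y$, at distances between $w$ and $2w$. So the vertices of $\beta$ within height $3w/4$ of $y$ lie on one subwalk of vertical extent at most $4w$, which has diameter at most $wR^{o(1)}$. Consequently the terms of the sum defining $X_y$ that are near the cutoff have exponentially small relative size. Apart from these, a move changes the sum by a bounded factor, and $|\Delta_mX_y|$ is at most $CN$ times the relative size of the terms on the faces of $m$. By Lemma~\ref{short}, each face belongs to $O(N)$ moves. This proves the first bound in \eqref{speed}, and shows that the truncation in $s_y$ has no effect.

The moves of $\gamma$ and of $\beta$ that affect $X_y$ are the same, unless $\beta$ shares a face with the rest of $\gamma$ within height $w$ of $y$. By Lemma~\ref{share}, this concerns at most $wR^{o(1)}$ levels. Since a marker has at least $N^8R^{-o(1)}$ blocks, the second bound follows from Lemma~\ref{lln}.
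\end{proof}

\subsection{Proof of Proposition~\ref{flow}}

Take independent real variables $\xi_\beta$ with a fixed smooth density supported in $[-1,1]$. Set
\[
\widetilde F(\gamma)=\E\bigl[F(\{z_\beta+w\xi_\beta\})\bigr]
\]
if $\gamma\in\Omega$ has a marker, and $\widetilde F(\gamma)=0$ otherwise. Typically $|F-\widetilde F|\le CN^{-19}$, and $\widetilde F$ vanishes near the boundary of $\Omega$. The assumptions on $G$ allow us to replace $F$ by $\widetilde F$. By \eqref{skew}, it then suffices to bound $\mu[G\,(D_1\widetilde F-V\nabla_1\widetilde F)]$. All the terms are polynomially bounded, so negligible families may be ignored.

For a fixed itinerary, $\widetilde F$ is a smooth function of the $X_\beta$. Its gradient has $\ell^1$ norm at most $1/R$, and its second derivatives are at most $N^{O(1)}/R^2$. Translation by $1$ preserves the itinerary and adds $1$ to each $X_\beta$. Taylor's formula and \eqref{speed} give
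\[
\Bigl|\sum_m{}'\,r_m\re(u_m)\Delta_m\widetilde F-V\nabla_1\widetilde F\Bigr|
\le\frac{N^{-1}R^{o(1)}}R+\frac{N^{O(1)}}R\,J(\gamma).
\]
Here the sum is over the moves that preserve the itinerary, and $J(\gamma)$ is the number of the other moves. Since $\mu[1_\Omega J]\le N^{O(1)}/R$ and $G=O(R)$, this part satisfies the required bound.

It remains to treat the moves that change the itinerary. The shunts among them contribute at most $N^{O(1)}R^{-1/2}$. The flip $\gamma\to\gamma'$ of a summit and its reverse together contribute
\begin{equation}\label{pair}
x^{|\gamma|}\,r_m\re(u_m)\,\bigl(G(\gamma)+G(\gamma')\bigr)\bigl(\widetilde F(\gamma')-\widetilde F(\gamma)\bigr).
\end{equation}
The arc of the summit belongs to a visit of $\gamma$ to the band next to the grid line. All the faces on that line which meet this visit are summits. On those in the middle of the visit, the arc has length $2$ and $\re u_m=0$. On the two at its ends, the arc has length $1$. The flips at these two faces have equal rates and opposite values of $\re u_m$, and they produce the same itinerary.

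If neither end face is crowded, the two resulting values of $G$ differ by at most $2N$, and those of $\widetilde F$ by at most $N^{O(1)}/R$. The two terms \eqref{pair} then add up to at most $N^{O(1)}x^{|\gamma|}$ in absolute value. The total over all such visits is at most $N^{O(1)}/R$. If an end face is crowded, we bound the remaining term by $CRx^{|\gamma|}$, and the total is at most $N^{O(1)}R^{-1/2}$. \qed

\section{Rotations}\label{s.rot}

\begin{lemma}\label{positive}
There is a $c>0$ such that $V\ge c$ for all large $R$.
\end{lemma}

\begin{proof}
Let $G(\gamma)$ be the imaginary part of the first line above $\gamma$. A move that increases $G$ must flip a face on that line whose arc lies below it. It cannot be a shunt, since this would be the last flip, and the second arc on that face would already reach above the line. So it is a flip, with $\im u_m\ge\sqrt3/2$. Every polygon has such a flip, and at most one move that decreases $G$. By reversibility, $G$ satisfies the assumptions of Proposition~\ref{flow}.

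Take $F\ge0$ with $\mu[F]\ge c$. Pairing each move with its reverse gives $\mu[F\,D_iG]\ge c\,\mu[F]$, where $D_i$ belongs to the constant field $i=(e^{i\pi/3}+e^{2i\pi/3})/\sqrt3$. Proposition~\ref{flow}, applied in these two directions, gives $\mu[F\,D_iG]=V\mu[F]+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $R$ is large and, after scaling, that $0\le F\le1$, that $F$ has Lipschitz constant $1/R$, and that it vanishes outside $R\K_s$. Let $\lambda$ be a small fixed power of $N$, and put $r=R\lambda^{-2}$ and $\sigma=R\lambda^{-4}$.

\medbreak\noindent{\bf Coordinates.}
Choose $\lambda^{O(1)}$ points $z_j$ that are $\sigma$-dense in the disk of radius $2R/s$. Let $d(K)$ be the vector with entries $\min(r,\dist(z_j,K))$, and let $\|\cdot\|$ be the maximum norm. If $K$ is connected, $K'\in R\K_s$ and $t=\|d(K)-d(K')\|\le3r/4$, then the Hausdorff distance between $K$ and $K'$ is at most $t+2\sigma$. Define
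\[
\Phi_0(u)=\sup_{K'}\bigl(F(K')-\psi(\|u-d(K')\|)\bigr)^+,\qquad
\psi(t)=\frac{2t}R+\Bigl(\frac{4t}r-1\Bigr)^+.
\]
If $K$ is connected and $\|u-d(K)\|\le\sigma$, comparison with $K'=K$ shows that only the sets with $\|u-d(K')\|\le6\sigma$ matter. On this ball, $\Phi_0$ therefore has Lipschitz constant $2/R$ and is within $C\sigma/R$ of $F(K)$. Let $\Phi$ be obtained by smoothing $\Phi_0$ at scale $\sigma/4$ in each coordinate. Its gradient has $\ell^1$ norm at most $2/R$ within $\sigma/2$ of $d(K)$. Its first and second derivatives are everywhere at most $\lambda^{O(1)}/R$ and $\lambda^{O(1)}/R^2$.

Summing over the vertices of $\gamma$, put
\[
G_j(\gamma)=-\lambda\log\Bigl(e^{-r/\lambda}+\sum_{z\in\gamma}\exp\bigl(-\sqrt{1+|z-z_j|^2/\lambda^2}\,\bigr)\Bigr),
\]
and $G=(G_j)$. Then $\|G(\gamma)-d(\gamma)\|\le C\lambda\log R$. Hence $\Phi(G(\gamma))$ is within $C\lambda^{-4}$ of $F(\gamma)$, and it vanishes outside $R\K_{s/2}$. The same holds for rotated polygons. As $\mu[\Omega]\le R^{o(1)}$, it suffices to prove that
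\begin{equation}\label{goal}
\Bigl|\frac{\partial}{\partial\theta}\,\mu[\Phi(G(e^{i\theta}\gamma))]\Bigr|\le\lambda^{-1}R^{o(1)}.
\end{equation}
By rotating $F$ and the points $z_j$, we may take $\theta=0$. Write $\Phi_j=(\partial_j\Phi)(G(\gamma))$, and let $\partial_b$ be the derivative under translation of $\gamma$ with velocity $b$. Since $G_j$ depends only on the distances to $z_j$, the derivative in \eqref{goal} equals
\[
\sum_j\mu[\Phi_j\,\partial_{b_j}G_j],\qquad b_j=iz_j.
\]

\noindent{\bf The balance of torques.}
Let $v(z)=iz$. By Lemma~\ref{short}, typically $\sum_m|\Delta_mG_j|\le\lambda R^{o(1)}$, and the moves based farther than $2r$ from $z_j$ make an exponentially small contribution. From $\mu[D_v(\Phi\circ G)]=0$ and Taylor's formula,
\[
\sum_j\mu[\Phi_j\,D_vG_j]=O(\lambda^{O(1)}/R).
\]
In the $j$th term, replace $v$ by the constant field $b_j$. Since $\sum_j|\Phi_j|\le2/R$, the total error is at most $r\lambda R^{-1+o(1)}=\lambda^{-1}R^{o(1)}$.

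Next write $b_j$ as a combination of $1$ and $e^{i\pi/3}$, with coefficients $O(R)$, and apply Proposition~\ref{flow} to $G_j$. Up to an error $\lambda^{O(1)}/R^2$, the factor $\Phi_j$ equals $(\partial_j\Phi)(d(\gamma))$. After multiplication by a cutoff that does not affect connected sets, this is $\lambda^{O(1)}/R$ times a function allowed in the proposition, with $s/2$ in place of $s$. So each $D_e$ may be replaced by $V\nabla_e$, with total error $\lambda^{O(1)}N^{-1}$. We choose $\lambda$ so that this is at most $\lambda^{-1}$. Finally, $|\nabla_eG_j-\partial_eG_j|\le C/\lambda$. We obtain
\[
V\,\Bigl|\sum_j\mu[\Phi_j\,\partial_{b_j}G_j]\Bigr|\le(1+V)\,\lambda^{-1}R^{o(1)},
\]
and \eqref{goal} follows from Lemma~\ref{positive}.

For the statement with $\chi$, note that $\Phi\circ G$, the $\Phi_j$, and their approximations by markers vanish on all typical polygons that come within $sR/4$ of $RZ$. On their supports, $\chi$ is unchanged by moves, unit translations and small rotations. So \eqref{skew} and the whole argument apply with $\chi\mu$ in place of $\mu$.
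\end{proof}

\section{Remarks}

\begin{itemize}
\item Dilations are the next symmetry required by \cite{LSWsaw,W}. For $v(z)=z$, the proof of Proposition~\ref{ward} gives $\sum_mr_mv_m=\sum_e\tau_e$ instead of $0$. To extend our method, one would have to show that this sum of local terms has no macroscopic effect. We do not know how to do so.
\item The proof does not identify $V$, and it does not need the local picture at an extremal point of the polygon to have a limit. It uses only that $V$ is the same for all markers and for the three lattice directions, and that it stays away from $0$.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{CGS} D. Chelkak, A. Glazman and S. Smirnov, Discrete stress-energy tensor in the loop $O(n)$ model, arXiv:1604.06339.

\bibitem{Sq} Counting and displacement of square-lattice self-avoiding walks, arXiv:2612.12470.

\bibitem{DH} H. Duminil-Copin and A. Hammond, Self-avoiding walk is sub-ballistic, Comm. Math. Phys. 324 (2013), 401--423.

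\bibitem{DKKMO} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and M. Oulamara, Rotational invariance in critical planar lattice models, arXiv:2012.11672.

\bibitem{DS} H. Duminil-Copin and S. Smirnov, The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$, Ann. of Math. 175 (2012), 1653--1665.

\bibitem{GM} A. Glazman and I. Manolescu, Self-avoiding walk on $\mathbb Z^2$ with Yang--Baxter weights: universality of critical fugacity and 2-point function, arXiv:1708.00395.

\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, Further results on the rate of convergence to the connective constant of the hypercubical lattice, Quart. J. Math. Oxford 13 (1962), 108--110.

\bibitem{IC} Y. Ikhlef and J. Cardy, Discretely holomorphic parafermions and integrable loop models, arXiv:0810.5037.

\bibitem{K} H. Kesten, On the number of self-avoiding walks, J. Math. Phys. 4 (1963), 960--969.

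\bibitem{LSW} G. Lawler, O. Schramm and W. Werner, Conformal restriction: the chordal case, J. Amer. Math. Soc. 16 (2003), 917--955.

\bibitem{LSWsaw} G. Lawler, O. Schramm and W. Werner, On the scaling limit of planar self-avoiding walk, Proc. Sympos. Pure Math. 72, Part 2 (2004), 339--364.

\bibitem{M} N. Madras, A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons, J. Statist. Phys. 78 (1995), 681--699.

\bibitem{N} B. Nienhuis, Critical and multicritical $O(n)$ models, Physica A 163 (1990), 152--157.

\bibitem{Ostrip} OpenAI, Critical strip-crossing mass on the honeycomb lattice, preprint (2026), github.com/openai/math.

\bibitem{Oren} OpenAI, Renewal and changes of law for critical honeycomb walks, preprint (2026), same repository.

\bibitem{Omass} OpenAI, Mass and covering exponents for fixed-length honeycomb walks, preprint (2026), same repository.

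\bibitem{Omark} OpenAI, Marked polygon correlations and one-arc bounds, preprint (2026), same repository.

\bibitem{Ounif} OpenAI, Uniform marked-polygon estimates and sharp finite bridge moments, preprint (2026), same repository.

\bibitem{OFK} OpenAI, Conformal limits of critical square-lattice random-cluster interfaces, preprint (2026), same repository.

\bibitem{W} W. Werner, The conformally invariant measure on self-avoiding loops, J. Amer. Math. Soc. 21 (2008), 137--169.

\end{thebibliography}
\end{document}
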